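\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\title{Central limit theorems for the ground state energy of disordered crystals in the reduced Hartree--Fock model}
\author{Claude}
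\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a three-dimensional crystal whose nuclei have independent random charges and positions, with electrons described by the Coulomb reduced Hartree--Fock model at zero temperature. We prove that the ground state energy of a supercell of side $L$ satisfies a central limit theorem at scale $L^{3/2}$, with a polynomial rate, and we determine when the limiting variance vanishes. The nuclei may be point charges, the disorder may be discrete, and we assume neither a spectral gap nor weak disorder. Normal approximation was known in the Thomas--Fermi--von Weizs\"acker model, where the influence of a nucleus decays exponentially. Here we show instead that the energy under a smooth cutoff of width $\ell$ is determined by the nuclei under the cutoff up to an error $O(\ell)$, which is below the scale $\ell^{3/2}$ of its fluctuations. For Gaussian-driven displacements of smeared nuclei, the Malliavin--Stein method gives the rate $L^{-1}$ in total variation.
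\end{abstract}

\noindent\textbf{\textit{Keywords:}} reduced Hartree--Fock model, random alloy, quantitative central limit theorem, Stein's method, Malliavin calculus.

\tableofcontents

\section{Introduction}

The energy of a random alloy is usually computed by drawing the nuclei at random in a periodic box and solving a mean-field model for the electrons. The result is a random variable, and one would like to know its law when the box is large. Laws of large numbers for the energy were proved by Blanc, Le Bris and Lions \cite{BLL} for Thomas--Fermi type models and by Blanc and Lewin \cite{BL} for the many-body Schr\"odinger model. Fluctuations are understood in the Thomas--Fermi--von Weizs\"acker (TFW) model, for which Fischer and Kniely \cite{FK} obtained a quantitative normal approximation. Their argument has three ingredients.
\begin{itemize}
\item[(i)] The electronic density and the electrostatic potential obey bounds that do not depend on the size of the system.
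\item[(ii)] The effect of changing one nucleus decays exponentially with the distance. This is a theorem of Nazar and Ortner \cite{NO}, extended to point charges in \cite{FK}.
\item[(iii)] The energy is therefore a sum of almost locally dependent terms, and Stein's method applies.
\end{itemize}

The TFW model has no orbitals, and so it does not distinguish metals from insulators. The simplest self-consistent model that does is the reduced Hartree--Fock (rHF) model \cite{So91}, which is Kohn--Sham theory without exchange and correlation. For perfect crystals it was studied in \cite{CLBL,CDL}. Canc\`es, Lahbabi and Lewin \cite{CLL} formulated it for disordered crystals and proved the thermodynamic limit for Yukawa forces. They left the Coulomb case open for lack of screening estimates, and noted that bounds of type (i) had not been established in rHF theory. Later work covers dilute defects with Yukawa forces \cite{La}, and small defects or weak disorder at positive temperature \cite{Le,CZ}. We know of no result on the fluctuations of the Coulomb rHF ground state energy.

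The real obstacle is (ii), which one cannot expect at zero temperature. An insulator screens a charge only partially \cite{CL}, and in a metal the response to a defect is expected to have slowly decaying Friedel oscillations. In a disordered crystal we do not even know which case occurs. In this paper we prove the central limit theorem (CLT) without any information on the spectrum near the Fermi level.

\smallskip
We now describe the model. Fix $z_*>0$ and $a\in[0,\frac12)$, and put $\cS=[0,z_*]\times[-a,a]^3$. For an integer $L$, let $\T_L=\R^3/L\Z^3$ and $\Lambda_L=\Z^3/L\Z^3$. A \emph{configuration} is a family $\omega=(z_k,\eta_k)_{k\in\Lambda_L}$ of points of $\cS$. It places a nucleus of charge $z_k$ at $R_k=k+\eta_k$, and $z_k=0$ is a vacancy. Random configurations always have \textbf{independent and identically distributed} entries $\omega_k=(z_k,\eta_k)$, with an arbitrary law that does not depend on $L$.

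The electrons are described by an operator $\gamma$ on $L^2(\T_L)$ in the set
\[
\cK_\omega=\Big\{0\le\gamma\le1,\quad \Tr\gamma=\sum_k z_k,\quad \Tr(-\Delta\gamma)<\infty\Big\},
\]
and $\rho_\gamma(x)=\gamma(x,x)$ is their density. Let $G(x)=1/(4\pi|x|)$, let $G_L$ be the mean-zero solution of $-\Delta G_L=\delta_0-L^{-3}$ on $\T_L$, and put $D_L(f)=\iint G_L(x-y)f(x)f(y)\,dxdy$. Set $r_0=\frac12-a$, fix a radial probability density $\chi\in C_c^\infty(B_{r_0})$, and let
\[
\mu=\sum_k z_k\,\chi(\cdot-R_k).
\]
We treat two energy functionals.

\begin{hyp}\label{h1}
{\rm(Point nuclei)} With the Madelung constant $M_L=\lim_{x\to0}(G_L-G)(x)$,
\[
\cE_\omega(\gamma)=\Tr(-\Delta\gamma)-\sum_k z_k(G_L*\rho_\gamma)(R_k)+\frac12D_L(\rho_\gamma)+\frac12\sum_{j\ne k}z_jz_kG_L(R_j-R_k)+\frac{M_L}2\sum_kz_k^2 .
\]
\end{hyp}

\begin{hyp}\label{h2}
{\rm(Smeared nuclei, as in \cite{CLL})} $\ \cE_\omega(\gamma)=\Tr(-\Delta\gamma)+\frac12D_L(\rho_\gamma-\mu)$.
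\end{hyp}

The ground state energy is $E_L=E_L(\omega)=\min_{\cK_\omega}\cE_\omega$. It is the integral over $\T_L$ of an energy density $e_\omega$, defined in \eqref{def_e} below. We write $Z$ for a standard normal variable, and $d_{\rm K}$ and $d_{\rm TV}$ for the Kolmogorov and total variation distances. Our main result is the following.

\begin{theorem}\label{thm_main}
Assume Hypothesis \ref{h1} or \ref{h2}. There are $e_\infty\in\R$, $\sigma\ge0$ and a constant $C=C(z_*,a,\chi)$ such that the following statements hold.

{\rm(1)} For all $L\ge18$,
\[
\big|\E E_L-e_\infty L^3\big|\le CL\qquad\text{and}\qquad\big|L^{-3/2}\sqrt{\Var E_L}-\sigma\big|\le CL^{-1/2}.
\]

{\rm(2)} If $\sigma>0$, there is $C'=C'(z_*,a,\chi,\sigma)$ such that for all $L\ge18$,
\[
d_{\rm K}\Big(\frac{E_L-e_\infty L^3}{\sigma L^{3/2}},\,Z\Big)\le C'\Big(\frac{\log L}{L}\Big)^{3/8}.
\]

{\rm(3)} The energy density converges to a white noise: for every Lipschitz function $f$ on $\T_1$,
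\[
L^{-3/2}\int_{\T_L}f(x/L)\big(e_\omega(x)-\E e_\omega(x)\big)dx\ \longrightarrow\ \sigma\|f\|_{L^2(\T_1)}Z\qquad\text{in law as }L\to\infty.
\]
\end{theorem}

Let $\cS_0\subset\cS$ be the support of the law of $\omega_0$. We will see that every periodic configuration $\varpi$ has an energy per cell $e_\infty(\varpi)=\lim L^{-3}E_L(\varpi)$, where $L$ runs through the multiples of its period.

\begin{theorem}\label{thm_var}
Assume Hypothesis \ref{h1} or \ref{h2}. Then $\sigma=0$ if and only if all periodic configurations with entries in $\cS_0$ have the same energy per cell. In particular, $\sigma>0$ in each of the following cases.
\begin{itemize}
\item[\rm(a)] Hypothesis \ref{h2} holds and $z_0$ is not almost surely constant.
\item[\rm(b)] Hypothesis \ref{h1} holds and $0<\PP(z_0=0)<1$.
\item[\rm(c)] Hypothesis \ref{h1} holds and the support of $z_0$ contains two charges $z$ and $z'$, with $z'$ above a threshold that depends only on $z$.
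\item[\rm(d)] Hypothesis \ref{h2} holds, the support of $\eta_0$ has nonempty interior, and $z_0$ is a positive constant, small enough in terms of $\chi$ and this support.
\end{itemize}
\end{theorem}

When the disorder is a regular function of Gaussian variables, we obtain a better rate in a stronger distance.

\begin{hyp}\label{h3}
Hypothesis \ref{h2} holds, $z_k=z>0$ is deterministic, and $\eta_k=\Psi(\xi_k)$, where the $\xi_k$ are independent standard Gaussian vectors in $\R^m$ and $\Psi:\R^m\to[-a,a]^3$ is Lipschitz.
\end{hyp}

\begin{theorem}\label{thm_TV}
Assume Hypothesis \ref{h3} and $\sigma>0$. There is a constant $C'$ such that for all large $L$,
\[
d_{\rm TV}\Big(\frac{E_L-\E E_L}{\sqrt{\Var E_L}},\,Z\Big)\le\frac{C'}{L}.
\]
\end{theorem}

All three theorems rest on one deterministic inequality, Theorem \ref{thm_loc}. If two configurations agree on the support of a Lipschitz function $g$, then
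\[
\Big|\int g^2\,(e_\omega-e_{\omega'})\Big|\le C\int|\nabla g|^2 .
\]
For a sharp cutoff to a cube of side $\ell$, the right side is of the surface order $\ell^2$. This exceeds the size $\ell^{3/2}$ of the fluctuations and is of no use for a CLT. For a smooth cutoff it is of order $\ell$, which is small enough. Applying the inequality on all dyadic scales, we approximate $E_L$ by a sum of locally dependent variables, to which we apply Stein's method. We never need to estimate the response to a single defect.

Several of our tools are borrowed. The localization identity is the classical IMS formula. Smoothly localized energies are used in stochastic homogenization by Armstrong, Kuusi and Mourrat \cite{AKM}, and decompositions into levels with growing range of dependence by Fischer \cite{Fi}. Our upper bound on the potential adapts a maximum principle argument from TFW theory \cite{So90}. The lower bound on the variance is a projection argument in the style of Wehr and Aizenman \cite{WA}.

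We close with some comments on the scope of the results.
\begin{itemize}
\item[1)] We do not claim that the rates are optimal. A sum of $L^3$ independent terms would give $L^{-3/2}$.
\item[2)] The proof uses the convexity of the rHF functional and does not cover models with exchange. We treat only supercells, and we do not identify $e_\infty$ with the infinite-volume variational problem of \cite{CLL}.
\end{itemize}

Section \ref{sec2} collects facts on ground states and on normal approximation. Theorems \ref{thm_main} and \ref{thm_var} are proved in Section \ref{sec3}, and Theorem \ref{thm_TV} in Section \ref{sec4}.

\section{Preliminaries and technical lemmas}\label{sec2}

Throughout, $L\ge5$, and $C,C_1,C_2,\dots$ denote constants that depend only on $z_*$, $a$ and $\chi$ unless we say otherwise. Configurations and functions on $\T_L$ are identified with their periodic extensions. The open cell $Q_k=k+(-\frac12,\frac12)^3$ contains the ball $B_{r_0}(R_k)$. For a random variable $X$ we write $[X]_p=\|X-\E X\|_p$.

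\subsection{Ground states and the energy density}

We first put the two models in the common form
\begin{equation}\label{common}
\cE_\omega(\gamma)=\Tr\big((-\Delta+A)\gamma\big)+\frac12D_L(\rho_\gamma-\mu)-\frac{c_\chi}2\sum_kz_k^2 .
\end{equation}
Under Hypothesis \ref{h2} we take $A=0$ and $c_\chi=0$. Under Hypothesis \ref{h1} we take
\[
w=G-G*\chi,\qquad A=-\sum_kz_k\,w(\cdot-R_k),\qquad c_\chi=(G*\chi*\chi)(0).
\]
By Newton's theorem, $0\le w\le G$ and $w$ is supported in $B_{r_0}$. Likewise $w_2=G-G*\chi*\chi=w+w*\chi$ is supported in $B_{2r_0}$. Comparing Laplacians and means, we find on $\T_L$ that
\begin{equation}\label{newton}
G_L*\chi=G_L-w+L^{-3}\!\int w,\qquad G_L*\chi*\chi=G_L-w_2+2L^{-3}\!\int w .
\end{equation}
Insert these identities in $D_L(\rho_\gamma-\mu)$. The constant terms cancel because $\int\rho_\gamma=\sum_kz_k$, and \eqref{common} follows.

In both cases $A\le0$ and $\|A\|_{L^2(Q_k)}\le C$. The compact embedding $H^2(Q_k)\subset L^\infty(Q_k)$, used in each cell, gives $\|Au\|_2\le\frac12\|\Delta u\|_2+C\|u\|_2$. Hence $K=-\Delta+A$ is self-adjoint on $H^2(\T_L)$, has compact resolvent, and satisfies
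\begin{equation}\label{K_bounds}
K\ge-C_0,\qquad\|u\|_\infty\le C\big(\|Ku\|_2+\|u\|_2\big),
\end{equation}
uniformly in $L$ and $\omega$.

The next lemma is standard; compare \cite[Section 4]{CDL}. The Fermi level is absorbed in the additive constant of $V$.

\begin{lemma}\label{lem_gs}
The functional $\cE_\omega$ has a minimizer. A state $\gamma\in\cK_\omega$ with density $\rho$ is a minimizer if and only if there is $V\in C^2(\T_L)$ such that
\begin{equation}\label{scf}
-\Delta V=\rho-\mu,\qquad\1_{(-\infty,0)}(H)\le\gamma\le\1_{(-\infty,0]}(H),\qquad H=K+V .
\end{equation}
In this case, write $\gamma=\sum_in_i|u_i\rangle\langle u_i|$, where $(u_i)$ is an orthonormal basis with $Hu_i=\lambda_iu_i$, and put
\[
\beta=\sum_in_i\lambda_i|u_i|^2=\sum_{\lambda_i<0}\lambda_i|u_i|^2 .
\]
Then $\rho$, $\nabla V$ and the energy density
\begin{equation}\label{def_e}
e_\omega=\beta-V\rho+\frac12|\nabla V|^2-\frac{c_\chi}2\sum_kz_k^2\,\chi(\cdot-R_k)
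\end{equation}
depend only on $\omega$, and $E_L(\omega)=\int_{\T_L}e_\omega$.
\end{lemma}

\begin{proof}
A minimizing sequence has bounded kinetic energy. Along a subsequence it therefore converges in trace norm, and its densities converge in $L^2$. The limit is a minimizer.

Let $\gamma\in\cK_\omega$ and let $V$ be any solution of $-\Delta V=\rho-\mu$. Since $\rho\in L^3$, the function $V$ is H\"older continuous. For $\tilde\gamma\in\cK_\omega$ with density $\tilde\rho$, we have
\[
\cE_\omega(\tilde\gamma)-\cE_\omega(\gamma)=\Tr H(\tilde\gamma-\gamma)+\tfrac12D_L(\tilde\rho-\rho).
\]
Thus $\gamma$ is a minimizer if and only if it minimizes $\Tr H\tilde\gamma$ over the convex set $\cK_\omega$. This means that \eqref{scf} holds for a suitable additive constant in $V$. Then $\gamma$ has finite rank and $u_i\in H^2\subset C^{0,1/2}$. By Schauder theory $V\in C^2$, and the $u_i$ are $C^2$ away from point nuclei.

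The same identity shows that any other minimizer has the same density and solves \eqref{scf} with the same $V$, hence has the same $\beta$. For fixed $\gamma$, the function $\beta-V\rho$ does not change when a constant is added to $V$. So $e_\omega$ is well defined. Finally, $\int(\beta-V\rho)=\Tr K\gamma$ and $\int|\nabla V|^2=D_L(\rho-\mu)$.
\end{proof}

If all the charges vanish, then $\gamma=0$ and we agree to take $V=0$.

\subsection{Uniform bounds}

\begin{lemma}\label{lem_bounds}
Every solution of \eqref{scf} satisfies
\[
\|V\|_\infty+\|\nabla V\|_\infty+\|\rho\|_\infty+\|e_\omega\|_\infty\le C .
\]
\end{lemma}

\begin{proof}
We may assume that $\sum_kz_k>0$.

{\bf Step 1: lower bound on $V$.} Suppose that $\min V=V(x_0)=-m<0$, and put $U=V+m\ge0$. Since $\Delta U\le\|\mu\|_\infty\le C$ and $U(x_0)=0$, the mean value inequality gives $\int_{B_1(x_0)}U\le C$. Let $\zeta\ge0$ be a smooth cutoff supported in $B_1(x_0)$ and equal to $1$ on $B=B_{1/2}(x_0)$. Then
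\[
\int_B\rho\le\int\zeta\rho=\int\zeta\mu-\int U\Delta\zeta\le C_1 .
\]
Fix an integer $n\ge2C_1$ and orthonormal functions $f_1,\dots,f_n\in C_c^\infty(B)$, obtained by translating fixed functions. Since $A\le0$,
\[
\langle f_j,Hf_j\rangle\le\|\nabla f_j\|_2^2+\|f_j\|_\infty^2\int_BU-m\le C_2-m .
\]
On the other hand $H\ge-(m+C_0)$, so that $H\ge-(m+C_0)\gamma$ by \eqref{scf}. Consequently,
\[
n\,\frac{m-C_2}{m+C_0}\le\sum_{j=1}^n\langle f_j,\gamma f_j\rangle\le\int_B\rho\le\frac n2 .
\]
Hence $m\le2C_2+C_0$.

{\bf Step 2: bound on $\rho$.} By Step 1 and the Trotter formula, $|\exp(-H/2)u|\le C\exp(-K/2)|u|$ pointwise. By \eqref{K_bounds}, the norm of $\exp(-K/2)$ from $L^2$ to $L^\infty$ is at most $C$. Therefore
\[
\rho(x)\le\sum_i\exp(-\lambda_i)|u_i(x)|^2\le\|\exp(-H/2)\|_{L^2\to L^\infty}^2\le C .
\]
Since $H\ge-C$, we also get $|\beta|\le C\rho\le C$.

{\bf Step 3: upper bound on $V$.} Let $\Phi=V+A$ be the total potential. It is continuous with values in $[-\infty,\infty)$, and equals $-\infty$ exactly at the charged point nuclei. Away from these, $\Delta\Phi=-\rho$ under Hypothesis \ref{h1}, and $\Delta\Phi=\mu-\rho\ge-\rho$ under Hypothesis \ref{h2}. Moreover, occupied eigenvalues are nonpositive, so
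\[
\Delta\rho=2\sum_in_i\big(|\nabla u_i|^2+(\Phi-\lambda_i)|u_i|^2\big)\ge2\Phi\rho .
\]
Thus $\Delta(\Phi+\rho)\ge\rho\ge0$ on the open set $\{\Phi>1\}$. This set is not the whole torus, since otherwise integration would give $\int\rho\le0$. The maximum principle yields $\Phi\le1+\|\rho\|_\infty$ everywhere.

Outside the balls $B_{r_0}(R_k)$ we have $V=\Phi\le C$. Inside such a ball, the function $V+\|\rho\|_\infty|x-R_k|^2/6$ is subharmonic, so $V\le C$ there too. Finally, $\|\nabla V\|_\infty\le C(\|V\|_\infty+\|\Delta V\|_\infty)\le C$, and the bound on $e_\omega$ follows from \eqref{def_e}.
\end{proof}

The next lemma settles all questions of measurability.

\begin{lemma}\label{lem_cont}
For fixed $L$, the functions $e_\omega$ and $\nabla V$ depend continuously on $\omega$ in the uniform norm.
\end{lemma}

\begin{proof}
Let $\omega^n\to\omega$. By Lemma \ref{lem_bounds}, the potentials $V^n$ converge in $C^1$ along a subsequence, and $A^n\to A$ in $L^2$. By \eqref{K_bounds}, $H^n$ converges in the norm resolvent sense to an operator $H=K+V$, so the eigenvalues converge. Choose $j$ with $\lambda_j(H)>0$. The first $j$ eigenfunctions of $H^n$ are bounded in $H^2$. Along a further subsequence they converge uniformly, and their occupation numbers converge. The limit solves \eqref{scf} for $\omega$, and we conclude by the uniqueness in Lemma \ref{lem_gs}.
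\end{proof}

\subsection{Two tools for normal approximation}

\begin{lemma}\label{lem_dep}
Let $(X_\alpha)_{\alpha\in I}$ be finitely many bounded random variables, where $X_\alpha$ is a function of $(\omega_k)_{k\in J_\alpha}$. Suppose that each set $J_\alpha$ meets at most $D$ of the sets $J_{\alpha'}$, itself included. Put $S=\sum_\alpha X_\alpha$.
\begin{itemize}
\item[\rm(i)] $\Var S\le D\sum_\alpha\Var X_\alpha$.
\item[\rm(ii)] If $|X_\alpha|\le M$ for all $\alpha$, then $[S]_p\le CM\sqrt{pD|I|}$ for all $p\ge2$.
\item[\rm(iii)] {\rm(Chen and Shao \cite[Theorem 2.7]{CS})} If $\Var S>0$, then
\[
d_{\rm K}\Big(\frac{S-\E S}{\sqrt{\Var S}},Z\Big)\le75\,D^{10}\,\frac{|I|\max_\alpha[X_\alpha]_3^3}{(\Var S)^{3/2}} .
\]
\end{itemize}
\end{lemma}

Part (i) follows from the Cauchy--Schwarz inequality. For (ii), split $I$ greedily into $D$ classes within which the sets $J_\alpha$ are disjoint, and apply Hoeffding's inequality to each class.

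Now let $\xi$ be a standard Gaussian vector, let $\xi'$ be an independent copy, and define
\[
\mathcal Rh(\xi)=\int_0^\infty\exp(-t)\,\E'\,h\Big(\exp(-t)\xi+\sqrt{1-\exp(-2t)}\,\xi'\Big)dt .
\]
This operator is a contraction on $L^2$ and on $L^\infty$. If $h$ depends only on certain coordinates, so does $\mathcal Rh$. We use the Malliavin--Stein bound of Nourdin and Peccati \cite{NP} in the following form; see \cite[Theorem 5.2]{No}.

\begin{lemma}\label{lem_MS}
Let $F$ be a Lipschitz function of $\xi$ with $\Var F>0$, and let $DF$ be its gradient. Then
\[
d_{\rm TV}\Big(\frac{F-\E F}{\sqrt{\Var F}},Z\Big)\le\frac{2\sqrt{\Var\langle DF,\mathcal RDF\rangle}}{\Var F}.
\]
\end{lemma}

\section{General disorder under Hypothesis \ref{h1} or \ref{h2}}\label{sec3}

The following estimate is the core of the paper. Cubes are always parallel to the axes.

\begin{theorem}\label{thm_loc}
Let $\omega$ and $\omega'$ be configurations with periods $L,L'\ge5$ and potentials $V,V'$. Let $g$ be a real Lipschitz function, and assume one of the following:
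\begin{itemize}
\item[\rm(i)] $L=L'$ and $g$ is defined on $\T_L$;
\item[\rm(ii)] $g$ is defined on $\R^3$ and vanishes outside a cube of side at most $\min\{L,L'\}$.
\end{itemize}
If $\omega_k=\omega'_k$ whenever $Q_k$ meets $\{g\ne0\}$, then
\begin{equation}\label{loc}
\Big|\int g^2(e_\omega-e_{\omega'})\Big|+\int g^2|\nabla V-\nabla V'|^2\le C\int|\nabla g|^2 .
\end{equation}
\end{theorem}

We postpone the proof to Section \ref{sec_loc}, and first deduce Theorems \ref{thm_main} and \ref{thm_var}.

\subsection{Finite range approximations}

Let $h(x)=\prod_{i=1}^3\cos(\pi x_i/2)\1_{\{|x_i|<1\}}$. Then $|\nabla h|\le\pi/2$ and $\sum_{\alpha\in\Z^3}h(x-\alpha)^2=1$. For an integer $r\ge2$ and $y\in\Z^3$, put $\theta_{r,y}(x)=r^{-3/2}h((x-y)/r)$. Splitting $\Z^3$ into the cosets of $r\Z^3$, we see that
\begin{equation}\label{theta}
\sum_{y\in\Z^3}\theta_{r,y}^2=1,\qquad\sum_{y\in\Z^3}|\nabla\theta_{r,y}|^2\le Cr^{-2}.
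\end{equation}
Let $\omega^{r,y}$ be the configuration of period $2r+1$ that agrees with $\omega$ on $y+\{-r,\dots,r\}^3$, and let $V^{r,y}$ be its potential. Define
\[
e^{(r)}=\sum_{y\in\Z^3}\theta_{r,y}^2\,e_{\omega^{r,y}},\qquad\bff^{(r)}=\sum_{y\in\Z^3}\theta_{r,y}^2\,\nabla V^{r,y}.
\]
These functions are $L$-periodic and, by Lemma \ref{lem_bounds}, bounded by $C$. Their values at $x$ depend only on the $\omega_k$ with $|k-x|_\infty<2r$, through a formula that does not involve $L$ and commutes with lattice translations.

\begin{corollary}\label{cor_loc}
If $L\ge2r+1$, then for every $\omega$ and every Lipschitz function $g$ on $\T_L$,
\[
\Big|\int_{\T_L}g^2\big(e_\omega-e^{(r)}\big)\Big|+\int_{\T_L}g^2\big|\nabla V-\bff^{(r)}\big|^2\le C\int_{\T_L}\big(|\nabla g|^2+r^{-2}g^2\big).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm_loc} (ii) to $\omega$, $\omega^{r,y}$ and the function $g\theta_{r,y}$. Then sum over $y\in\{1,\dots,L\}^3$ and use \eqref{theta}. For the second term, use also the convexity of $|\cdot|^2$.
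\end{proof}

From now on $L\ge18$. Let $r_L$ be the largest power of $2$ with $9r_L\le L$, so that $r_L>L/18$. A \emph{scale} is a power of $2$ between $2$ and $r_L$. For $\ell\le L$, a \emph{cutoff of width $\ell$} is a function $g$ on $\T_L$ with $|g|\le1$ and $|\nabla g|\le2/\ell$ that vanishes outside a cube of side $4\ell$. The last condition is void if $4\ell\ge L$.

For each scale $r$ we fix a partition of unity. Let $n=\lfloor L/r\rfloor$ and $s=L/n\in[r,2r]$, and for $\alpha\in(\Z/n\Z)^3$ let $g_{r,\alpha}$ be the periodization of $h(x/s-\alpha)$. These are cutoffs of width $r$, and $\sum_\alpha g_{r,\alpha}^2=1$. On the support of $g_{r,\alpha}$, the functions $e^{(r)}$ and $e^{(2r)}$ depend only on the sites $k$ with $|k-s\alpha|_\infty\le5s$. So Lemma \ref{lem_dep} applies with $D=21^3$ to their integrals against $g_{r,\alpha}^2$ and a deterministic weight.

\begin{lemma}\label{lem_scales}
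Let $r$ be a scale and $p\ge2$.
\begin{itemize}
\item[\rm(i)] If $g$ is a cutoff of width $L$, then $\big[\int g^2(e_\omega-e^{(r)})\big]_p\le C\sqrt p\,L^{3/2}r^{-1/2}$.
\item[\rm(ii)] If $g$ is a cutoff of width $r$, then $\big[\int g^2e^{(r)}\big]_p\le C\sqrt p\,r^{3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g$ be a cutoff of width $\ell\ge2$, and let $q$ be a scale with $2q\le\min\{\ell,r_L\}$. Put
\[
X_\alpha=\int(gg_{q,\alpha})^2\big(e^{(2q)}-e^{(q)}\big).
\]
At most $C(\ell/q)^3$ of the functions $gg_{q,\alpha}$ are nonzero. Each is bounded by $1$, has gradient at most $4/q$, and is supported in a set of volume at most $Cq^3$. Corollary \ref{cor_loc}, used for $q$ and for $2q$, gives $|X_\alpha|\le Cq$. By Lemma \ref{lem_dep} (ii),
\begin{equation}\label{level}
\Big[\int g^2\big(e^{(2q)}-e^{(q)}\big)\Big]_p\le C\sqrt p\,q\,(\ell/q)^{3/2}=C\sqrt p\,\ell^{3/2}q^{-1/2}.
\end{equation}
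Since $|e^{(2)}|\le C$, the same argument gives $\big[\int g^2e^{(2)}\big]_p\le C\sqrt p\,\ell^{3/2}$.

To prove (ii), take $\ell=r$ and add \eqref{level} for all scales $q<r$ to this last bound. To prove (i), take $\ell=L$ and sum \eqref{level} over the scales $r\le q<r_L$. The remaining term satisfies $|\int g^2(e_\omega-e^{(r_L)})|\le CL\le CL^{3/2}r^{-1/2}$ by Corollary \ref{cor_loc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

For a scale $r$, put
\[
Y_r(k)=\int_{Q_k}e^{(r)},\qquad S_r=\sum_{k\in\Lambda_L}Y_r(k)=\int_{\T_L}e^{(r)} .
\]
The variable $Y_r(k)$ is a bounded function of $(\omega_{k+j})_{|j|_\infty\le2r}$, and this function depends neither on $k$ nor on $L$. Since $L\ge8r+1$, we have
\[
\E S_r=L^3m_r,\qquad\Var S_r=L^3\sigma_r^2,
\]
where $m_r=\E Y_r(0)$ and $\sigma_r^2=\sum_{|j|_\infty\le4r}\operatorname{Cov}(Y_r(0),Y_r(j))$ do not depend on $L$.

\medskip
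\noindent\textit{Proof of (1).} Corollary \ref{cor_loc} and Lemma \ref{lem_scales} (i), both with $g=1$, give
\begin{equation}\label{mean_var}
\big|L^{-3}\E E_L-m_r\big|\le Cr^{-2},\qquad\big|L^{-3/2}\sqrt{\Var E_L}-\sigma_r\big|\le Cr^{-1/2}.
\end{equation}
Any two powers of $2$, other than $1$, are scales when $L$ is large. Hence $(m_r)$ and $(\sigma_r)$ are Cauchy sequences, and their limits $e_\infty$ and $\sigma$ satisfy
\begin{equation}\label{limits}
|m_r-e_\infty|\le Cr^{-2},\qquad|\sigma_r-\sigma|\le Cr^{-1/2}.
\end{equation}
Taking $r=r_L$ in \eqref{mean_var} and \eqref{limits} proves (1).

\medskip
\noindent\textit{Proof of (2).} Here constants may also depend on $\sigma$, and we may assume that $L$ is large. Let $r$ be the largest power of $2$ not exceeding $L^{3/4}(\log L)^{1/4}$. Then $r$ is a scale and $\sigma_r\ge\sigma/2$.

Write $S_r=\sum_\alpha X_\alpha$ with $X_\alpha=\int g_{r,\alpha}^2e^{(r)}$. There are at most $(L/r)^3$ terms, and $[X_\alpha]_3\le Cr^{3/2}$ by Lemma \ref{lem_scales} (ii). By Lemma \ref{lem_dep} (iii), the variable $S^*=(S_r-\E S_r)/(\sigma_rL^{3/2})$ satisfies
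\[
d_{\rm K}(S^*,Z)\le C\,\frac{(L/r)^3\,r^{9/2}}{L^{9/2}}=C\Big(\frac rL\Big)^{3/2}.
\]
By (1) and Lemma \ref{lem_scales} (i),
\[
\frac{E_L-e_\infty L^3}{\sigma L^{3/2}}=\frac{\sigma_r}\sigma S^*+Y,\qquad\text{where}\quad\|Y\|_p\le C\sqrt{p/r}\quad\text{for all }p\ge2.
\]
Markov's inequality with $p=\log L$ gives $\PP(|Y|>t)\le1/L$ for $t=3C\sqrt{\log L/r}$. The normal density is bounded, so
\[
d_{\rm K}\Big(\frac{\sigma_r}\sigma S^*+Y,Z\Big)\le d_{\rm K}(S^*,Z)+C\Big|\frac{\sigma_r}\sigma-1\Big|+t+\frac1L\le C\Big(\frac rL\Big)^{3/2}+C\sqrt{\frac{\log L}r}.
\]
With our choice of $r$, both terms are of order $(\log L/L)^{3/8}$.

\medskip
\noindent\textit{Proof of (3).} We can write $f(x/L)=c_1g(x)^2-c_2$, where $g$ is a cutoff of width $L$ and $c_1,c_2$ depend only on $f$. By Lemma \ref{lem_scales} (i), replacing $e_\omega$ by $e^{(r)}$ changes the variable in (3) by at most $C_fr^{-1/2}$ in $L^2$.

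Now fix $r$. By Lemma \ref{lem_dep} (i), replacing $f(x/L)$ by $f(k/L)$ on each cell $Q_k$ causes a further error $O(1/L)$ in $L^2$. We are left with
\[
L^{-3/2}\sum_{k\in\Lambda_L}f(k/L)\big(Y_r(k)-m_r\big).
\]
Its variance tends to $\sigma_r^2\|f\|_2^2$. It converges in law to $\sigma_r\|f\|_2Z$, by Lemma \ref{lem_dep} (iii) if $\sigma_r\|f\|_2>0$ and trivially otherwise. Letting $r\to\infty$ finishes the proof. \hfill$\square$

\subsection{Proof of Theorem \ref{thm_var}}

Let $\varpi$ be periodic, and let $L\ge2r+1$ be a multiple of its period. By Corollary \ref{cor_loc}, $L^{-3}E_L(\varpi)$ is within $Cr^{-2}$ of the mean value of $e^{(r)}$, which does not depend on $L$. Hence $e_\infty(\varpi)$ exists. Taking $r=\lfloor(L-1)/2\rfloor$, we get
\begin{equation}\label{per}
|E_L(\varpi)-L^3e_\infty(\varpi)|\le CL .
\end{equation}

{\bf Step 1: the criterion.} Suppose that $e_\infty(\varpi)$ is the same for all periodic $\varpi$ with entries in $\cS_0$. Every configuration on $\T_L$ is periodic, so \eqref{per} gives $\Var E_L\le CL^2$, and $\sigma=0$.

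For the converse, let $B$ be a cube of $R^3$ sites, with $R\ge5$ and $L\ge2R$. Let $Q$ be the union of its closed cells, and put
\[
g_1=\min\{1,\dist(\cdot,Q^c)\},\qquad g_2=\min\{1,\dist(\cdot,Q)\}.
\]
The functions $1-g_1^2-g_2^2$, $\nabla g_1$ and $\nabla g_2$ are bounded by $1$ and vanish at distance more than $1$ from $\partial Q$. Regard $\omega|_B$ as a configuration of period $R$. Lemma \ref{lem_bounds} and Theorem \ref{thm_loc} (ii) give
\[
E_L(\omega)=E_R(\omega|_B)+\int g_2^2e_\omega+O(R^2).
\]
If $\omega=\omega'$ outside $B$, then Theorem \ref{thm_loc} (i), applied to $g_2$, yields
\begin{equation}\label{swap}
\big|E_L(\omega)-E_L(\omega')-E_R(\omega|_B)+E_R(\omega'|_B)\big|\le C_3R^2 .
\end{equation}

Now suppose that $e_\infty(\varpi)>e_\infty(\varpi')$, where $\varpi$ and $\varpi'$ have entries in $\cS_0$. By \eqref{per}, there is a common period $R$ with $E_R(\varpi)-E_R(\varpi')>C_3R^2+1$. By Lemma \ref{lem_cont}, this inequality persists on neighborhoods $\mathcal U$ of $\varpi|_B$ and $\mathcal U'$ of $\varpi'|_B$, and these have positive probability.

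By \eqref{swap}, the values of $F_B=\E[E_L\,|\,\omega|_B]$ on $\mathcal U$ exceed its values on $\mathcal U'$ by at least $1$. Hence $\Var F_B\ge\PP(\mathcal U)\PP(\mathcal U')$. Choose $\lfloor L/R\rfloor^3$ disjoint translates of $B$. The corresponding variables $F_B-\E E_L$ are projections of $E_L-\E E_L$ on mutually orthogonal subspaces. Therefore
\[
\Var E_L\ge\lfloor L/R\rfloor^3\,\PP(\mathcal U)\PP(\mathcal U'),
\]
and $\sigma>0$.

{\bf Step 2: case (a).} Let $e_\infty(z)$ be the energy per cell of the constant configuration $(z,\eta)$. By translation invariance it does not depend on $\eta$. Under Hypothesis \ref{h2}, the trial state $t\gamma$ shows that $e_\infty(tz)\le te_\infty(z)$ for $t\in[0,1]$. The least kinetic energy $T_L$ in $\cK_\omega$ is obtained by filling plane waves, and $L^{-3}T_L\to c_{\rm F}z^{5/3}$ for a universal $c_{\rm F}>0$. So $e_\infty(z)>0$ for $z>0$, and $e_\infty(\cdot)$ is strictly increasing. Step 1 applies.

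{\bf Step 3: cases (b) and (c).} Let $\varpi$ have charges $z$ at the points of a translate of $R\Z^3$, and vacancies elsewhere. Fill the lowest Dirichlet eigenfunctions of the ball $B_{R/2}$ with total occupation $z$, and average the resulting state over rotations. Its kinetic energy is at most $c(z+z^{5/3})R^{-2}$, with $c$ universal. Its density $\rho_0$ is radial, so $G*\rho_0\le zG$, and
\[
-z\int G\rho_0+\frac12\int(G*\rho_0)\rho_0\le-\frac z2\int G\rho_0\le-\frac{z^2}{4\pi R}.
\]
Place a copy of this state around each nucleus. By Newton's theorem these disjoint neutral atoms do not interact, and hence
\[
R^3e_\infty(\varpi)\le c(z+z^{5/3})R^{-2}-\frac{z^2}{4\pi R}.
\]
For $z>0$ and large $R$ this is negative, whereas the empty configuration has zero energy. This proves (b). For $R=1$ it shows that $e_\infty(z)\to-\infty$ as $z\to\infty$, which proves (c).

{\bf Step 4: case (d).} Let $\varpi$ have period $2$ and constant charge $z\le1$. In this step we may take $z_*=1$. Write $\mu=z\mu_1$, put $U=G_2*\mu_1$, and let $\mathcal M(\varpi)=\frac1{16}D_2(\mu_1)$.

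Filling plane waves gives a state of constant density, so $E_L\le T_L+z^2\mathcal ML^3$. In particular, for large even $L$ the minimizer has kinetic energy at most $Cz^{5/3}L^3$. Since $U$ is the divergence of a bounded periodic field, the Hoffmann-Ostenhof inequality $\|\nabla\sqrt\rho\|_2^2\le\Tr(-\Delta\gamma)$ gives
\[
\Big|\int\rho U\Big|\le C\|\nabla\rho\|_1\le2C\|\sqrt\rho\|_2\|\nabla\sqrt\rho\|_2\le Cz^{4/3}L^3 .
\]
Expanding $D_L(\rho-\mu)$, we obtain $E_L\ge T_L+z^2\mathcal ML^3-z\int\rho U$. Altogether,
\[
e_\infty(\varpi)=c_{\rm F}z^{5/3}+z^2\mathcal M(\varpi)+O(z^{7/3}).
\]
By \eqref{newton}, as a function of the position $R_0$ of one nucleus, $8\mathcal M$ equals a constant plus $\sum_{k\in\Lambda_2\setminus\{0\}}G_2(R_0-R_k)$. This function has Laplacian $7/8$, so it is not constant on any open set. We can thus choose two configurations with different values of $\mathcal M$, and Step 1 applies when $z$ is small. \hfill$\square$

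\subsection{Proof of Theorem \ref{thm_loc}}\label{sec_loc}

Objects attached to $\omega'$ carry a prime. In case (ii) the cube embeds in both tori, and all integrals below are over this cube. Put $W=V'-V$. On $\{g\ne0\}$ we have $A=A'$ and $\mu=\mu'$, so that
\begin{equation}\label{poisson}
H=H'-W,\qquad-\Delta W=\rho'-\rho\qquad\text{on }\{g\ne0\}.
\end{equation}
The last terms of $e_\omega$ and $e_{\omega'}$ in \eqref{def_e} also agree on this set.

{\bf Step 1: comparison of $\beta$ and $\beta'$.} The function $gu_i'$ belongs to $H^1(\T_L)$, the form domain of $H$. Testing $H'u_i'=\lambda_i'u_i'$ against $g^2u_i'$ and using \eqref{poisson}, we get
\[
\langle gu_i',Hgu_i'\rangle=\int\Big(g^2(\lambda_i'-W)+|\nabla g|^2\Big)|u_i'|^2 .
\]
Dropping the positive spectrum of $H$, we also have
\[
\langle gu_i',Hgu_i'\rangle\ge\sum_{\lambda_j<0}\lambda_j\,|\langle gu_j,u_i'\rangle|^2 .
\]
Multiply by $n_i'\in[0,1]$ and sum over $i$. Bessel's inequality on $\T_{L'}$ gives $\sum_in_i'|\langle gu_j,u_i'\rangle|^2\le\int g^2|u_j|^2$. Since the $\lambda_j$ in the sum are negative, we conclude that
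\begin{equation}\label{band}
\int g^2\beta\le\int g^2(\beta'-W\rho')+\int|\nabla g|^2\rho' .
\end{equation}

{\bf Step 2: the electrostatic terms.} By \eqref{def_e}, on $\{g\ne0\}$,
\[
e_\omega-e_{\omega'}=(\beta-\beta'+W\rho')+V(\rho'-\rho)-\nabla V\cdot\nabla W-\tfrac12|\nabla W|^2 .
\]
By \eqref{poisson} and an integration by parts,
\[
\int g^2V(\rho'-\rho)=\int g^2\,\nabla V\cdot\nabla W+2\int gV\,\nabla g\cdot\nabla W .
\]
The terms containing $\nabla V\cdot\nabla W$ cancel. Together with \eqref{band}, this gives
\begin{align*}
\int g^2(e_\omega-e_{\omega'})&\le\int|\nabla g|^2\rho'+2\int gV\,\nabla g\cdot\nabla W-\frac12\int g^2|\nabla W|^2\\
&\le\int|\nabla g|^2\big(\rho'+4V^2\big)-\frac14\int g^2|\nabla W|^2 .
\end{align*}
By Lemma \ref{lem_bounds}, $\rho'+4V^2\le C$. The same inequality holds with $\omega$ and $\omega'$ exchanged, and \eqref{loc} follows. \hfill$\square$

\section{Gaussian displacements under Hypothesis \ref{h3}}\label{sec4}

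In this section we prove Theorem \ref{thm_TV}. Constants may now depend on $\Psi$. The variance in Lemma \ref{lem_MS} is commonly estimated by a second-order Poincar\'e inequality \cite{NPR}, but we do not know that $E_L$ has a second derivative. We use instead the following finite range approximation of its first derivative. We write $D_k$ for the gradient in $\xi_k$.

\begin{lemma}\label{lem_der}
The energy $E_L$ is a Lipschitz function of $(\xi_k)$, and $|D_kE_L|\le C$. For every scale $r$ there are random vectors $v_{r,k}$, depending only on the $\xi_j$ with $|j-k|_\infty\le2r$, such that almost surely
\[
|v_{r,k}|\le C,\qquad\sum_{k\in\Lambda_L}|D_kE_L-v_{r,k}|^2\le CL^3r^{-2}.
\]
\end{lemma}

We first derive the theorem from this lemma.

\subsection{Proof of Theorem \ref{thm_TV}}

Put $\Gamma_k=D_kE_L\cdot\mathcal RD_kE_L$ and $\Gamma_{r,k}=v_{r,k}\cdot\mathcal Rv_{r,k}$. By Lemma \ref{lem_der} and the properties of $\mathcal R$, the variable $\Gamma_{r,k}$ is bounded by $C$ and depends only on the $\xi_j$ with $|j-k|_\infty\le2r$. Moreover,
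\begin{equation}\label{Gamma}
\sum_k\E|\Gamma_k-\Gamma_{r,k}|^2\le C\sum_k\E|D_kE_L-v_{r,k}|^2\le CL^3r^{-2}.
\end{equation}
Lemma \ref{lem_dep} (i), applied to the independent variables $\xi_k$ with $D=Cr^3$, shows that
\[
\Big[\sum_k\Gamma_{2,k}\Big]_2\le CL^{3/2},\qquad\Big[\sum_k(\Gamma_{2r,k}-\Gamma_{r,k})\Big]_2\le CL^{3/2}r^{1/2}
\]
for every scale $r<r_L$. At the top scale, the Cauchy--Schwarz inequality and \eqref{Gamma} give
\[
\Big\|\sum_k(\Gamma_k-\Gamma_{r_L,k})\Big\|_2\le CL^3r_L^{-1}\le CL^2 .
\]
Summing over the scales, we obtain $[\sum_k\Gamma_k]_2\le CL^2$. By Theorem \ref{thm_main} (1), $\Var E_L\ge\sigma^2L^3/2$ for large $L$. Lemma \ref{lem_MS} now bounds the total variation distance by $C\sigma^{-2}L^{-1}$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem_der}}

Let $\omega$ and $\omega'$ be configurations on $\T_L$ with all charges equal to $z$, and let $(\gamma,V)$ solve \eqref{scf} for $\omega$. We claim that
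\begin{equation}\label{HF}
0\le E_L(\omega')-E_L(\omega)+\int(\mu'-\mu)V\le\frac12D_L(\mu'-\mu).
\end{equation}
The upper bound follows by using $\gamma$ as a trial state for $\omega'$. For the lower bound, note that $\frac12D_L(f)\ge\int fV-\frac12\int|\nabla V|^2$ whenever $\int f=0$, with equality for $f=\rho-\mu$. Hence, for every admissible $\gamma'$,
\[
\cE_{\omega'}(\gamma')\ge\Tr H\gamma'-\int\mu'V-\frac12\int|\nabla V|^2\ge\Tr H\gamma-\int\mu'V-\frac12\int|\nabla V|^2 .
\]
The right side equals $E_L(\omega)-\int(\mu'-\mu)V$, which proves the claim.

For fixed $L$, the right side of \eqref{HF} is $O(|\eta'-\eta|^2)$. So $E_L$ is differentiable in $\eta$, with $\nabla_{\eta_k}E_L=-z\int\chi(\cdot-R_k)\nabla V$. This is bounded by Lemma \ref{lem_bounds}. Thus $E_L$ is Lipschitz in $(\xi_k)$, and almost surely
\[
D_kE_L=-z\,\Psi'(\xi_k)^{\top}\int\chi(x-R_k)\nabla V(x)\,dx .
\]
Define $v_{r,k}$ by the same formula with $\bff^{(r)}$ in place of $\nabla V$. It is bounded and has the required range of dependence. Finally,
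\[
\sum_k|D_kE_L-v_{r,k}|^2\le C\sum_k\int_{Q_k}\big|\nabla V-\bff^{(r)}\big|^2\le CL^3r^{-2},
\]
by Corollary \ref{cor_loc} with $g=1$. \hfill$\square$

\end{document}
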